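\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sol}{\mathcal{S}}

\begin{document}
\title[Three minimal disks and four minimal spheres]{Three minimal disks in mean-convex balls and four minimal spheres in $S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Riemannian 3-ball whose boundary is mean-convex and not minimal contains at least 3 embedded free-boundary minimal disks. Neither an interior curvature condition nor genericity is assumed. The same argument gives at least 4 embedded minimal 2-spheres in every Riemannian 3-sphere, as conjectured by Yau. The main new ingredient is a linking estimate for stacks of many sheets near a degenerate stable solution. We also construct a positively curved 3-ball with concave boundary that contains no properly embedded free-boundary minimal disk.
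\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Every Riemannian 2-sphere carries three simple closed geodesics, by the work of Lusternik-Schnirelmann \cite{LS} and Grayson \cite{Grayson}. This theorem has two natural counterparts for minimal surfaces. In what follows all metrics are smooth, and an embedded disk $\Sigma\subset M$ is always properly embedded, meaning that $\Sigma\cap\partial M=\partial\Sigma$.

\begin{problem}[{minimal spheres \cite[Problem 89]{Yau}}]\label{prob_spheres}
Does every Riemannian 3-sphere contain 4 embedded minimal 2-spheres?
\end{problem}

\begin{problem}[{minimal disks \cite[Problem 2]{SSWZ}}]\label{prob_disks}
Does every Riemannian 3-ball contain 3 embedded free-boundary minimal disks?
\end{problem}

For Problem \ref{prob_spheres} (minimal spheres), one solution is due to Simon-Smith \cite{Smith}. A second one was obtained by White \cite{White91} for positive Ricci curvature and by Haslhofer-Ketover \cite{HK1} for bumpy metrics. Wang-Zhou \cite{WZ1} proved a multiplicity-one theorem for unstable min-max surfaces and deduced that there are 4 solutions in both of these cases. For arbitrary metrics, the best result so far is their recent construction of 2 solutions \cite{WZ2}.

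For Problem \ref{prob_disks} (minimal disks), Gr\"uter-Jost \cite{GJ} found one solution in convex domains of $\R^3$. In strictly convex balls with nonnegative Ricci curvature, Haslhofer-Ketover \cite{HK2} found 2 solutions, and 3 for generic metrics. Sarnataro-Stryker-Wang-Zhou \cite{SSWZ} removed the genericity assumption by extending the multiplicity-one theorem to manifolds with boundary. If the boundary is merely strictly mean-convex, they obtain one disk. If in addition there are no degenerate stable spheres or disks, they obtain three surfaces, each of which is a disk or a sphere.

Our main result removes the curvature condition from these theorems, relaxes strict convexity to weak mean-convexity, and allows degenerate metrics.

\begin{theorem}[minimal disks]\label{thm_disks}
Let $M$ be a Riemannian 3-ball whose boundary has mean curvature $H\geq 0$, $H\not\equiv 0$. Then $M$ contains at least 3 embedded free-boundary minimal disks.
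\end{theorem}

\begin{corollary}[Euclidean domains]
Every smooth mean-convex 3-ball in $\R^3$, in particular every smooth convex body, contains at least 3 embedded free-boundary minimal disks.
\end{corollary}

The proof applies equally in the closed case, where it settles Yau's problem.

\begin{theorem}[minimal spheres]\label{thm_spheres}
Every Riemannian 3-sphere contains at least 4 embedded minimal 2-spheres.
\end{theorem}

The numbers 3 and 4 are optimal, see Remark \ref{rem_sharp}. Moreover, without a hypothesis on the boundary the answer to Problem \ref{prob_disks} (minimal disks) is negative.

\begin{theorem}[nonexistence]\label{thm_none}
There is a Riemannian 3-ball with positive sectional curvature and concave boundary that contains no embedded free-boundary minimal disk.
\end{theorem}

We leave open the borderline case $H\equiv 0$. Also, we do not claim that the area comparison between the first two solutions in \cite{HK2} persists in our generality.\\

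The difficulty in Theorems \ref{thm_disks} and \ref{thm_spheres} is that min-max may return a stable surface with multiplicity, or a sphere in place of a disk. Suppose that there are only finitely many solutions. We first cut $M$ along stable surfaces that minimize area to one side, and attach long capped necks. This is a compact version of Song's cylindrical ends \cite{Song}, which were used for spheres and disks in \cite{WZ1,SSWZ}. We show that solutions of bounded area do not enter the necks, and that the full 3-parameter or 4-parameter sweepout can be realized with area bounded independently of the neck length.

The stable surfaces $\Sigma$ that survive this cutting are degenerate, and area decreases on both of their sides. Such surfaces can indeed occur with multiplicity \cite{WZ0}. For each large $k$ we construct a $(k+1)$-parameter family of stacks of $k$ sheets near $\Sigma$, whose width satisfies
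\begin{equation}\label{eq_intro}
k|\Sigma|<\omega\leq k|\Sigma|+C/k.
\end{equation}
These numbers cannot all be integer multiples of finitely many areas. Hence no stable surface survives, and we conclude by the multiplicity-one theorems.

Two sheets joined by a neck or half neck appear in \cite{HK1,HK2}. The use of many sheets is due to Wang-Zhou \cite{WZ2}, who stack the leaves of a global foliation and argue by induction on $k$, assuming that $\Sigma$ is the only minimal sphere. Our family is local, and the strict lower bound in \eqref{eq_intro} comes from a direct linking argument, so other solutions cannot interfere with it. The estimate is modeled on Hingston's theorem \cite{Hingston} on degenerate closed geodesics, where critical values appear just above those of high iterates.

\section{The min-max argument}

We call $(M,g)$ \emph{admissible} if it is a 3-ball with $H\geq0$, $H\not\equiv0$, or a 3-sphere. In the first case we set $p=3$, and a \emph{slice} is a smooth embedded disk transverse to $\partial M$. In the second case we set $p=4$, and a slice is a smooth embedded 2-sphere. A \emph{solution} is an embedded minimal sphere or an embedded free-boundary minimal disk. We write $\Sol(g,\Lambda)$ for the set of solutions of area at most $\Lambda$, and $\lambda(\Sigma)$ for the lowest eigenvalue of the second variation of area at $\Sigma$.

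The following standard facts about minimal surfaces $S$ with free or empty boundary will be used repeatedly.
\begin{itemize}
\item $S$ cannot touch $\partial M$ tangentially, since $\partial M$ is connected, mean-convex and not minimal.
\item (Monotonicity) For $x\in S$ and small $r$ we have $|S\cap B_r(x)|\geq cr^2$, with constants depending only on the local geometry.
\item (Maximum principle) Let $t$ be a function with $\nabla t\neq0$ and $\nabla t$ tangent to $\partial M$. If the area element of its level sets has positive derivative along $\nabla t$ at $x$, then $t|_S$ has no local maximum at $x$. Indeed, at such a maximum $\nabla^St=0$ and $\Delta_St\leq0$, even if $x\in\partial S$, whereas tangency to the level set gives $\Delta_St>0$.
\end{itemize}

\subsection{Compactness and min-max}

\begin{theorem}[compactness \cite{CS,White87,FL,ACS}]\label{thm_cpt}
Let $g_i,g$ be admissible metrics with $g_i\to g$ smoothly, and let $S_i\in\Sol(g_i,\Lambda)$. Then a subsequence converges with finite multiplicity to some $S\in\Sol(g,\Lambda)$, as varifolds, in the Hausdorff sense, and smoothly away from finitely many points. If the multiplicity is at least 2, then $S$ is stable. If $S_i'$ is a second such sequence with $S_i\cap S_i'=\emptyset$, then the limits are either disjoint, or equal and stable.
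\end{theorem}

Let us recall how this form of the statement follows from the references. The divergence theorem bounds $|\partial S_i|$, so Gauss-Bonnet bounds $\int_{S_i}|A|^2$. Convergence then follows from the curvature estimates and removable singularity theorems of \cite{CS,White87} in the interior and of \cite{FL} at the boundary (see also \cite[Theorem 29]{ACS} and \cite[Theorem 3.3]{SSWZ}). The limit is two-sided since $M$ is simply connected, so $S$ minus small balls around the exceptional points lifts to $S_i$. Hence no loop in $S$ crosses another loop or a proper arc exactly once, and $S$ is a sphere or a disk. Finally, two disjoint sheets converging to $S$ yield a positive Jacobi field away from finitely many points, which implies stability.\\

A \emph{family} is a continuous map $\Phi$ from a finite cubical complex $X$ to the space of slices with the smooth topology, together with a possibly empty subcomplex $Z\subset X$. We use two kinds of families.
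\begin{itemize}
\item In an \emph{oriented family}, each slice comes with a continuous choice of one of the two regions $\Omega$ that it bounds.
\item In an \emph{unoriented family} no such choice is made. Slices may degenerate to points or graphs, as in \cite[Section 7.2]{WZ1}, and all slices over $Z$ are degenerate.
\end{itemize}
The \emph{width} $\omega(\Phi,g)$ is the infimum of $\max_{z\in X}|\Phi'(z)|$ over all families $\Phi'$ of the same kind that are homotopic to $\Phi$ relative to $Z$.

\begin{theorem}[min-max theorem \cite{WZ1,SSWZ}]\label{thm_minmax}
Let $(M,g)$ be admissible. Suppose that $\omega(\Phi,g)$ is positive and larger than the area of every slice over $Z$. Then there are pairwise disjoint solutions $S_1,\dots,S_n$ and positive integers $m_j$ such that
\[
\omega(\Phi,g)=\sum_j m_j|S_j|,
\]
and $m_j=1$ whenever $S_j$ is unstable.
\end{theorem}

For the 3-sphere this is \cite[Theorems 7.2 and 7.3]{WZ1}. For balls with $H>0$ it is \cite[Theorems 3.4 and 1.3]{SSWZ}, where the topological control comes from \cite{FS}. If only $H\geq0$, choose $u$ vanishing on $\partial M$ with positive outward derivative, and apply the theorem to $g_i=e^{2u/i}g$, which has $H>0$. The widths converge, and $\sum m_j$ is bounded by monotonicity. Since limits of stable solutions are stable, Theorem \ref{thm_cpt} (compactness) gives the assertion for $g$.\\

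An unoriented family determines a double cover $\tilde X\to X$. It consists of the pairs $(z,\Omega)$, where $\Omega$ is one of the regions bounded by $\Phi(z)$, with the $L^1$-topology on regions. For a degenerate slice these regions are $\emptyset$ and $M$. A map on $\tilde X$ is \emph{odd} if it changes sign under $\Omega\mapsto M\setminus\Omega$.

\begin{definition}[sweepout]
An unoriented family is a \emph{$j$-sweepout} if every continuous odd map $\tilde X\to\R^j$ that is constant on $\{(z,\emptyset):z\in Z\}$ has a zero.
\end{definition}

This property is invariant under homotopy relative to $Z$. The \emph{standard sweepout} of $B^3\subset\R^3$ or $S^3\subset\R^4$ consists of the sections $\{x\cdot v=s\}$, with $X=(S^{p-1}\times[-1,1])/\pm$ and $Z=\{|s|=1\}$. A map as in the definition descends to an odd map on the suspension $S^p$ of $S^{p-1}$. By the Borsuk-Ulam theorem, the standard sweepout is therefore a $p$-sweepout.

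\subsection{Collars and cores}

The following lemma is standard, cf. \cite{Amb,Song}.

\begin{lemma}[collars]\label{lem_collar}
Every solution $\Sigma$ has a neighborhood $\Sigma\times[-\delta,\delta]$, with $\Sigma=\{t=0\}$, in which
\begin{equation}\label{eq_collar}
g=f_t^2\,dt^2+g_t,\qquad d\mu_{g_t}=e^{\ell(x,t)}\,d\mu,\qquad \mu:=\mu_{g_0},
\end{equation}
and such that each function $\partial_t\ell(\cdot,t)$ is positive, negative or identically zero. If $\lambda(\Sigma)\neq0$, it has the sign of $\lambda(\Sigma)t$. If $\lambda(\Sigma)=0$, then
\begin{equation}\label{eq_cubic}
|\ell(x,t)|\leq C|t|^3.
\end{equation}
\end{lemma}

\begin{proof}
Let $\lambda=\lambda(\Sigma)$, and let $\phi>0$ be the first eigenfunction, with $\int\phi^2=1$. Write nearby surfaces as graphs of functions $u$, using the flow of an extension of the unit normal that is tangent to $\partial M$. Let $H(u)$ be the mean curvature of the graph and $\Theta(u)$ the cosine of its contact angle. The map
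\[
(u,c)\mapsto\Big(H(u)-\lambda u-c\phi,\ \Theta(u),\ \int u\phi\Big)
\]
between the usual H\"older spaces has invertible derivative at $(0,0)$, since the first eigenvalue is simple. The preimage of $(0,0,t)$ is a smooth curve with $u_t=t\phi+O(t^2)$ and $c(t)=O(t^2)$. The graphs of $u_t$ foliate a neighborhood of $\Sigma$, meet $\partial M$ orthogonally, and have mean curvature $\lambda u_t+c(t)\phi$. Their orthogonal trajectories give the coordinates \eqref{eq_collar}. Since $\partial_t\ell$ is $f_t$ times the mean curvature, the assertions follow.
\end{proof}

We write $\Sigma_t=\Sigma\times\{t\}$. Following \cite{Song}, the side $\{t>0\}$ is called \emph{contracting} if $\partial_t\ell>0$ for all small $t>0$, and \emph{expanding} if $\partial_t\ell<0$ for all small $t>0$. For the other side we replace $t$ by $-t$. A side containing only finitely many minimal leaves is either contracting or expanding.

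Consider the closure $N$ of a component of the complement of finitely many (possibly zero) disjoint solutions. The solutions that bound $N$ are its \emph{walls}. Let $\Sol(N)$ be the set of solutions in $N$ that are disjoint from the walls.

\begin{definition}[core]
We call $N$ a \emph{core} if:
\begin{enumerate}
\item every wall is contracting on the side of $N$,
\item $\Sol(N)$ is finite, and its elements are expanding on both sides,
\item in case $M$ is a ball, $N$ meets $\partial M$ and $\Sol(N)$ contains no sphere.
\end{enumerate}
\end{definition}

\begin{proposition}[existence of a core]\label{prop_core}
If only finitely many slices are solutions, then $M$ has a core.
\end{proposition}

\begin{proof}
If $M=S^3$, set $N_0=M$. If $M$ is a ball, let $\mathcal C$ be the set of stable embedded minimal spheres of area at most $|\partial M|$. By Schoen's estimate \cite{Schoen}, $\mathcal C$ is compact in the smooth topology (there is only one sheet in the convergence, since the spheres are connected and embedded and the limit is two-sided). In particular the enclosed volumes are bounded below. Limits of disjoint balls bounded by elements of $\mathcal C$ remain disjoint, since two such limits that touch would have the same boundary and hence coincide. So there is a finite, possibly empty, disjoint union $K$ of such closed balls that has maximal volume. Let $N_0$ be the closure of $M\setminus K$.

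We claim that there is no finite disjoint union $K'\supsetneq K$ of smooth closed balls in $\mathrm{Int}(M)$ whose complement is weakly mean-convex. Otherwise, minimize area in the isotopy class of $\partial M$ in $M\setminus \mathrm{Int}(K')$. By Meeks-Simon-Yau \cite[Theorem 1 and Section 6]{MSY}, a minimizing sequence converges as varifolds to a disjoint union of stable minimal spheres with multiplicities. These spheres belong to $\mathcal C$. Every arc from $\partial M$ to $\mathrm{Int}(K')$ meets one of them, because the minimizing sequence has area bounded below in each tube around the arc. Thus the outermost spheres bound disjoint balls covering $K'$, contrary to maximality.

By the claim, $\Sol(N_0)$ contains no sphere, since we could add the enclosed ball to $K$. Likewise no wall is expanding on the side of $N_0$, since we could add a collar to $K$. Hence the walls are contracting on that side.

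In both cases $N_0$ satisfies (1) and (3), and $\Sol(N_0)$ is finite. If some $\Sigma\in\Sol(N_0)$ has a contracting side, cut along $\Sigma$ and keep that side. This preserves (1) and (3) and decreases the number of elements of $\Sol(N_0)$. After finitely many steps we reach a core.
\end{proof}

The next theorem is proved in Section \ref{sec_cap}, independently of the rest of this section.

\begin{theorem}[capping]\label{thm_cap}
Let $N$ be a core, and let $V\subset N$ be a compact set that is disjoint from the walls and contains a collar of each element of $\Sol(N)$. There is $\Lambda_0<\infty$ such that for every $\Lambda\geq\Lambda_0$ there is an admissible manifold $(\hat M,\hat g)$, diffeomorphic to $M$ and containing $N$, with the following properties:
\begin{enumerate}
\item $\hat g=g$ on $V$, and $\Sol(\hat g,\Lambda)=\Sol(N)$,
\item $\hat M$ has a $p$-sweepout whose slices have area less than $\Lambda_0$.
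\end{enumerate}
Moreover, any two elements of $\Sol(N)$ intersect.
\end{theorem}

\subsection{Stacking estimate}

In this subsection $(M,g)$ is admissible, and $\Sigma$ is a solution that is a slice, has $\lambda(\Sigma)=0$, and is expanding on both sides. We fix a collar as in Lemma \ref{lem_collar} (collars), so thin that $|\Sigma_t|<|\Sigma|$ for $0<|t|\leq\delta$.

\begin{theorem}[stacking estimate]\label{thm_stack}
There are constants $k_0$ and $C_0$, depending only on the metric in the collar, such that for every $k\geq k_0$ there are pairwise disjoint solutions $S_j$ and positive integers $m_j$ with
\[
k|\Sigma|<\sum_jm_j|S_j|\leq k|\Sigma|+C_0/k.
\]
\end{theorem}

We begin with the inequality behind the lower bound. The idea is that spreading $k$ sheets at distance $d$ saves only $O(d^3)$ of area, by \eqref{eq_cubic}, whereas opening a neck between them costs much more than that.

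Fix $k$. For small $d>0$ let $I_j=((j-1)d,jd)$, where $j=1,\dots,k$. For a measurable set $\Omega\subset M$ define
\[
u_j(x)=\frac1d\int_{I_j}1_\Omega(x,t)\,dt\qquad(x\in\Sigma),
\]
and set
\[
q_j(\Omega)=\int_\Sigma\big(u_j-\tfrac12\big)\,d\mu,\qquad
h(\Omega)=\sum_{j=1}^k\int_\Sigma\big(|u_j-\tfrac12|-\tfrac14\big)^+d\mu.
\]
Both $q=(q_1,\dots,q_k)$ and $h$ are continuous in the $L^1$-topology, and
\begin{equation}\label{eq_holes}
\mu\big(\{x: u_j(x)\in\{0,1\}\text{ for some }j\}\big)\leq4h(\Omega).
\end{equation}

\begin{lemma}[area barrier]\label{lem_barrier}
Let $d$ be sufficiently small, depending on $k$, and set $\eta=d^{5/2}$. If a slice $S$ bounds a region $\Omega$ with $q(\Omega)=0$ and $h(\Omega)=\eta$, then $|S|>k|\Sigma|+\eta$.
\end{lemma}

\begin{proof}
Suppose that $|S|\leq k|\Sigma|+\eta$. Constants in this proof may depend on $k$ but not on $d$. Let $\pi(x,t)=x$, let $S^j=S\cap(\Sigma\times I_j)$, and let $n_j(x)$ be the number of points of $S^j$ above $x$. Denote by $\vartheta\in[0,\pi/2]$ the angle between $S$ and the leaves $\Sigma_t$.

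If $n_j(x)=0$ then $u_j(x)\in\{0,1\}$, so $\mu(\{n_j=0\})\leq4\eta$ by \eqref{eq_holes}. The Jacobian of $\pi|_S$ is $e^{-\ell}\cos\vartheta$. Hence the area formula and \eqref{eq_cubic} give
\begin{equation}\label{eq_chain}
|S^j|\geq\int_{S^j}\cos\vartheta\geq(1-Cd^3)\int_\Sigma n_j\,d\mu\geq|\Sigma|-C\eta.
\end{equation}
As the $S^j$ are disjoint, it follows that $|S^j|\leq|\Sigma|+C\eta$ for each $j$. So all terms in \eqref{eq_chain} agree up to $C\eta$, and therefore
\begin{equation}\label{eq_excess}
\int_{S^j}(1-\cos\vartheta)\leq C\eta,\qquad\int_{\{n_j\geq2\}}n_j\,d\mu\leq C\eta.
\end{equation}
Let $S'\subset S^j$ be the set where $\cos\vartheta\geq\frac12$ and $n_j\circ\pi=1$. By \eqref{eq_excess},
\begin{equation}\label{eq_split}
\int_{S'}\sin^2\vartheta\leq C\eta,\qquad|S^j\setminus S'|\leq C\eta.
\end{equation}

Let $\xi$ be a vector field compactly supported in the interior of $\Sigma$. Apply Stokes' theorem to the form $(\iota_\xi d\mu)\wedge dt$ on $\Omega\cap(\Sigma\times I_j)$. This form vanishes on the top and bottom faces, so
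\[
d\,\Big|\int_\Sigma u_j\operatorname{div}\xi\,d\mu\Big|\leq C\int_{S^j}|\xi\circ\pi|\sin\vartheta.
\]
Thus $u_j$ has bounded variation. Since $\pi$ is injective on $S'$ with Jacobian bounded below, \eqref{eq_split} yields $|Du_j|\leq F\mu+\beta$ for a function $F\geq0$ and a measure $\beta$ with
\[
\|F\|_{L^2}\leq C\eta^{1/2}/d=Cd^{1/4},\qquad\beta(\Sigma)\leq C\eta/d=Cd^{3/2}.
\]
The mean value of $u_j$ is $\frac12$, because $q_j=0$. By the Green representation formula (with Neumann conditions if $\Sigma$ is a disk), for almost every $x$ we have
\[
|u_j(x)-\tfrac12|\leq C\int_\Sigma\frac{F(y)\,d\mu(y)}{\operatorname{dist}(x,y)}+C\int_\Sigma\frac{d\beta(y)}{\operatorname{dist}(x,y)}=:v_1(x)+v_2(x).
\]
The kernel is uniformly bounded in $L^s$ for each $s<2$. Young's inequality with $s=12/7$ and $s=9/5$ gives $\|v_1\|_{L^{12}}\leq Cd^{1/4}$ and $\|v_2\|_{L^{9/5}}\leq Cd^{3/2}$. By Chebyshev's inequality,
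\[
\mu\big(\{|u_j-\tfrac12|>\tfrac14\}\big)\leq C(d^3+d^{27/10}).
\]
Summing over $j$ we get $d^{5/2}=h(\Omega)\leq Cd^{27/10}$, which is false for small $d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_stack} (stacking estimate)]
\emph{Step 1: The family.} Let $A=\delta/2$ and $k\geq2$. To a point $y=(a,t_1,s_1,\dots,s_{k-1})\in\R^{k+1}$ we associate heights and neck radii
\[
t_{j+1}=t_j+a+\max(s_j,0),\qquad\tau_j=\max(-s_j,0).
\]
Our parameter space is
\[
Y=\{0\leq a\leq A/k,\quad t_1\geq-A,\quad t_k\leq A,\quad s_j\geq-1\text{ for all }j\}.
\]
Since $t_k$ is a convex function of $y$, the set $Y$ is a compact convex body, and hence homeomorphic to a cube.

If $\Sigma$ is a sphere, fix two disjoint coordinate disks of radius 2 in $\Sigma$. If $\Sigma$ is a disk, fix instead two disjoint coordinate half disks of radius 2 centered on $\partial\Sigma$. Let $B_j$ be the concentric open (half) disk of radius $\tau_j$, taken in the first chart for odd $j$ and in the second for even $j$. Set $B_0=B_k=\emptyset$. Consider the union of the sheets and necks
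\begin{equation}\label{eq_stack}
\bigcup_{j=1}^k\big(\Sigma\setminus(B_{j-1}\cup B_j)\big)\times\{t_j\}\ \cup\ \bigcup_{j=1}^{k-1}\partial B_j\times[t_j,t_{j+1}],
\end{equation}
where $\partial B_j$ is the relative boundary in $\Sigma$. Let $\Omega_y$ consist of the points $(x,t)$ of the collar for which
\[
\#\{j: t_j<t,\ x\notin B_{j-1}\cup B_j\}
\]
is odd, together with the part of $M$ above the collar if $k$ is odd.

For small $\theta>0$, replace $t_j$ by $t_j+j\theta$ and $\tau_j$ by $\tau_j+\theta$ in \eqref{eq_stack}. Then round the corners by a fixed profile at scale $\theta/10$, using the radial coordinate and $t$. The result is a chain of $k$ spheres joined by tubes, or of $k$ disks joined by boundary strips, so it is a slice. This defines an oriented family $\Phi^\theta$ on $Y$, and we take $Z=\partial Y$. As $\theta\to0$, its regions converge to $\Omega_y$ in $L^1$, uniformly in $y$.

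\emph{Step 2: Upper bounds.} Whenever $\tau_j>0$ we have $t_{j+1}-t_j=a$. So the $j$-th neck adds area at most $Ca\tau_j$ and removes area at least $2c\tau_j^2$, where $c,C>0$ depend only on the collar. Using $Ca\tau_j\leq c\tau_j^2+C'a^2$, we obtain
\begin{equation}\label{eq_upper}
|\Phi^\theta(y)|\leq\sum_{j=1}^k|\Sigma_{t_j}|+C'ka^2-c\sum_{j=1}^{k-1}\tau_j^2+o(1)
\end{equation}
uniformly on $Y$, for fixed $k$ and $\theta\to0$. Since $ka^2\leq A^2/k$, for small $\theta$ this gives
\begin{equation}\label{eq_max}
\max_Y|\Phi^\theta|\leq k|\Sigma|+C_0/k,\qquad C_0:=C'A^2+1.
\end{equation}

Now let $y\in\partial Y$. If $a=0$, the term $C'ka^2$ vanishes. If $s_j=-1$ for some $j$, then \eqref{eq_upper} contains a gain of $c$. In the remaining cases $t_1=-A$, or $t_k=A$, or $a=A/k$ and hence $t_k-t_1\geq A/2$. Then some $|t_j|$ is at least $A/4$, and we gain
\[
c_1:=|\Sigma|-\max_{A/4\leq|t|\leq A}|\Sigma_t|>0.
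\]
Choose $k_0\geq 2$ with $C'A^2/k_0\leq\min(c,c_1)$. For $k\geq k_0$ we conclude that
\begin{equation}\label{eq_bdry}
\max_{\partial Y}|\Phi^\theta|\leq k|\Sigma|+o(1)\qquad\text{as }\theta\to0.
\end{equation}

\emph{Step 3: Linking.} Fix $k\geq k_0$. Choose $d<A/(2k)$ so small that Lemma \ref{lem_barrier} (area barrier) applies, and that $4\eta$ is less than the $\mu$-measure of each of the two (half) disks of radius 1 and of the complement of their union. Set
\[
G(\Omega)=\big(q(\Omega),h(\Omega)-\eta\big)\in\R^{k+1}.
\]
We claim that $y\mapsto G(\Omega_y)$ maps $\partial Y$ to $\R^{k+1}\setminus\{0\}$ with degree $\pm1$.

Suppose that $y\in\partial Y$ and $h(\Omega_y)\leq\eta$. By \eqref{eq_holes}, for all $x$ outside a set of measure $4\eta$ the function $1_{\Omega_y}(x,\cdot)$ jumps in each of the $k$ intervals $I_j$. Jumps only occur at the heights $t_1\leq\dots\leq t_k$, so $t_j\in I_j$ for all $j$. In particular $t_1>-A$, $t_k<A$ and $a<2d<A/k$. Moreover $s_j>-1$ for all $j$, since there are at most $k-2$ jumps above $B_j$. As $y\in\partial Y$, we must have $a=0$. Then $t_{j+1}>t_j$ forces $s_j>0$, so all $\tau_j$ vanish.

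The part of $\partial Y$ just described is parametrized by $(t_1,\dots,t_k)\in I_1\times\dots\times I_k$, and on it
\[
q_j(\Omega_y)=\pm|\Sigma|\big(t_j/d-j+\tfrac12\big).
\]
So $q$ has exactly one zero there. This zero is nondegenerate, and $h=0$ near it. In other words, the image of $\partial Y$ meets the closed ray $\{0\}\times(-\infty,0]$ exactly once, transversally, at the point $(0,-\eta)$. This proves the claim.

Finally, fix $\theta$ so small that the claim also holds for the regions of $\Phi^\theta$, that \eqref{eq_max} holds, and that the error in \eqref{eq_bdry} is less than $\eta/2$. Every oriented family on $Y$ that agrees with $\Phi^\theta$ on $\partial Y$ then contains a zero of $G$. By Lemma \ref{lem_barrier} (area barrier),
\[
\max_{\partial Y}|\Phi^\theta|<k|\Sigma|+\eta\leq\omega(\Phi^\theta,g)\leq k|\Sigma|+C_0/k.
\]
Theorem \ref{thm_minmax} (min-max theorem) now gives the assertion.
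\end{proof}

\subsection{Separating the widths}

We need a Lusternik-Schnirelmann statement that only involves solutions of bounded area. We deduce it by shrinking the metric in a small ball, in the spirit of the Gromov-Guth bisection argument \cite{Guth}.

\begin{proposition}[distinct widths]\label{prop_LS}
Let $(M,g)$ be admissible, and suppose that it has a $p$-sweepout whose slices have area less than $\Lambda$. If $\Sol(g,\Lambda)$ is finite and its elements are unstable and intersect pairwise, then it contains $p$ elements of distinct areas.
\end{proposition}

\begin{proof}
Choose a small ball $B$ and a smooth function $0\leq\psi\leq1$ with $\psi=1$ on $B$, whose support avoids $\partial M$ and all elements of $\Sol(g,\Lambda)$. Set $g^{(i)}=(1-i\eps\psi)g$ for $0\leq i<p$. By Theorem \ref{thm_cpt} (compactness), for small $\eps>0$ all elements of $\Sol(g^{(i)},\Lambda)$ avoid the support of $\psi$. Hence $\Sol(g^{(i)},\Lambda)=\Sol(g,\Lambda)$.

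Consider the odd function $v(\Omega)=\operatorname{vol}_g(\Omega\cap B)/\operatorname{vol}_g(B)-\frac12$. By the relative isoperimetric inequality there is $c>0$ such that
\begin{equation}\label{eq_iso}
|S\cap B|_g\geq c\quad\text{whenever $S$ bounds $\Omega$ with }|v(\Omega)|\leq\tfrac14.
\end{equation}

Let $1\leq j\leq p$ and $i=p-j$. Suppose that $\Phi$ is a $j$-sweepout with $g^{(i)}$-areas less than $\Lambda$, and set $\omega_j=\omega(\Phi,g^{(i)})$. Since $v$ has a zero on every $j$-sweepout, $\omega_j>0$. By Theorem \ref{thm_minmax} (min-max theorem) and our hypotheses, $\omega_j$ is the area of a single element of $\Sol(g,\Lambda)$.

If $j\geq2$, we may assume after a homotopy that all $g^{(i)}$-areas are less than $\omega_j+\eps c/2$. After subdividing, choose a subcomplex $X'\subset\{|v|\leq\frac14\}$ that contains $\{v=0\}$ in its interior. It is disjoint from $Z$. We claim that $\Phi|_{X'}$, with empty $Z$, is a $(j-1)$-sweepout. Otherwise there is an odd map $F:\tilde X'\to\R^{j-1}\setminus\{0\}$. If $\chi$ is a cutoff function on $X$ supported in the interior of $X'$ and equal to 1 on $\{v=0\}$, then $(v,\chi F)$ has no zero on $\tilde X$. This contradicts that $\Phi$ is a $j$-sweepout.

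By \eqref{eq_iso}, the slices of $\Phi|_{X'}$ have $g^{(i+1)}$-area less than $\omega_j-\eps c/2$. Starting from $j=p$ and iterating, we obtain $\omega_p>\dots>\omega_1$.
\end{proof}

\subsection{Conclusion of the argument}

The following statement contains Theorem \ref{thm_disks} (minimal disks) and Theorem \ref{thm_spheres} (minimal spheres).

\begin{theorem}[minimal disks and spheres]
Let $(M,g)$ be admissible. Either infinitely many slices are solutions, or there are $p$ slices that are unstable solutions, intersect pairwise, and have distinct areas.
\end{theorem}

\begin{proof}
Suppose that only finitely many slices are solutions. Let $N$ be the core from Proposition \ref{prop_core} (existence of a core), and let $V$ and $\Lambda_0$ be as in Theorem \ref{thm_cap} (capping). Every $\Sigma\in\Sol(N)$ is a slice. It has $\lambda(\Sigma)\leq0$, because it is expanding.

Suppose that $\lambda(\Sigma)=0$ for some $\Sigma\in\Sol(N)$. Let $k_0$ and $C_0$ be the constants of Theorem \ref{thm_stack} (stacking estimate) for a collar of $\Sigma$ contained in $V$. Given $S\in\Sol(N)$, consider the set of those $k$ for which the interval
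\begin{equation}\label{eq_interval}
\big(k|\Sigma|,\ k|\Sigma|+C_0/k\big]
\end{equation}
contains an integer multiple of $|S|$. If $|\Sigma|/|S|$ is rational, this set is finite. If it is irrational, the set has density zero, by equidistribution of $k|\Sigma|/|S|$ modulo 1. Since $\Sol(N)$ is finite, we can fix $k\geq k_0$ outside all of these sets.

Apply Theorem \ref{thm_cap} (capping) with $\Lambda=\max(\Lambda_0,k|\Sigma|+C_0)$, and then Theorem \ref{thm_stack} (stacking estimate) in $(\hat M,\hat g)$. The resulting solutions are disjoint and belong to $\Sol(N)$, so there is only one of them. A multiple of its area lies in \eqref{eq_interval}, contrary to the choice of $k$.

Thus all elements of $\Sol(N)$ are unstable. Proposition \ref{prop_LS} (distinct widths), applied to the capped manifold with $\Lambda=\Lambda_0$, completes the proof.
\end{proof}

\begin{remark}[sharpness]\label{rem_sharp}
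Nearly round 3-spheres with exactly 4 solutions are given in \cite{White91}, and the same reasoning applies to balls. By Nitsche \cite{Nitsche} the solutions in the round ball are the equatorial disks, which form a nondegenerate critical manifold $\mathbb{RP}^2$. By \cite{FL} and Lyapunov-Schmidt reduction, for small $\eps>0$ the solutions in the ellipsoid with semi-axes $1+\eps a_i$ correspond to the critical points of a function on $\mathbb{RP}^2$ of the form $\mathrm{const}-\eps\pi\sum a_iv_i^2+O_{C^2}(\eps^2)$. For distinct $a_i$ there are exactly 3 of them.
\end{remark}

\section{Capping off a core}\label{sec_cap}

In this section we prove Theorem \ref{thm_cap} (capping). If $N$ has no walls, then (1) and (2) hold with $\hat M=M$ and the standard sweepout, and only Section \ref{sec_frankel} is needed. Otherwise, we fix for each wall $\Gamma$ a half collar $\Gamma\times[0,\delta]\subset N$ as in \eqref{eq_collar}, such that
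\begin{equation}\label{eq_contr}
0<\partial_t\ell\leq Ct\qquad\text{for }0<t\leq\delta.
\end{equation}
We take these half collars disjoint from each other and from $V$. We also require $\Lambda_0$ to exceed the areas of the elements of $\Sol(N)$.

\subsection{Necks and caps}\label{sec_necks}

Consider a metric $f_t^2dt^2+g_t$ on the product of $\Gamma$ with an interval. We call it \emph{increasing} where the area element of $g_t$ has positive $t$-derivative. If $\Gamma$ is a disk, the lateral boundary has mean curvature
\begin{equation}\label{eq_lateral}
\kappa_{g_t}+\partial_n\log f_t,
\end{equation}
where $\kappa_{g_t}$ and $n$ are the geodesic curvature and the outward unit conormal of $\partial\Gamma$. No $t$-derivatives appear in \eqref{eq_lateral}. We will use two operations.
\begin{enumerate}
\item[(a)] Fix a function $b$ on the disk that vanishes on $\partial\Gamma$ and has positive outward derivative. Replacing $f_t$ by $e^{K(t)b}f_t$ adds $K\partial_nb$ to \eqref{eq_lateral} and leaves $g_t$ unchanged.
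\item[(b)] Multiplying the metric by $\rho(t)^2$ adds $2\rho'/\rho$ to the logarithmic derivative of the area element, and preserves the sign of \eqref{eq_lateral}.
\end{enumerate}

We first construct a cap for the wall $\Gamma$. As a model for its tip, take a small ball around the origin in $\R^3$ if $\Gamma$ is a sphere. If $\Gamma$ is a disk, take a small half ball in $\{x_3\geq0\}$ with the metric $e^{-2x_3}g_{\mathrm{eucl}}$, for which $\{x_3=0\}$ is strictly mean-convex. In polar coordinates both models have the above form and are increasing.

Choose a metric $g^c$ of this form on $\Gamma\times(-5,0]$ that equals the model near $t=-5$, with $t+5$ as the radius, and equals $f_0^2dt^2+g_0$ for $t\geq-3$. Applying (a) with $K\geq0$ supported in $(-5,-2)$, we make the lateral boundary mean-convex. Then choose a smooth nondecreasing function $\rho>0$, constant near $-5$ and equal to 1 on $[-1,\infty)$, such that $\rho^2g^c$ is increasing on $(-5,-1)$. This is possible by (b).

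Next, for large $L$ choose a smooth function $\sigma:[-L-2,\delta]\to[0,\delta]$ such that:
\begin{itemize}
\item $\sigma$ vanishes to infinite order at $-L-2$, and $0<\sigma'\leq1$ elsewhere,
\item $\sigma(t)=t$ for $t\geq1/L$,
\item on $\{t\leq-1\}$, all derivatives of $\sigma$ are bounded independently of $L$.
\end{itemize}
We attach $\Gamma\times(-L-5,0]$ and a tip point to each wall, and set
\[
\hat g=\rho(t+L)^2\big(f_{\sigma(t)}^2dt^2+g_{\sigma(t)}\big)\qquad\text{for }-L-2\leq t\leq\delta.
\]
For $t\leq-L-2$ we let $\hat g$ be the translate of $\rho^2g^c$, and on the rest of $N$ we let $\hat g=g$. We refer to $\{t\leq\delta\}$, $\{-L\leq t\leq0\}$ and $\{t\leq-L\}$ as the \emph{end}, the \emph{neck} and the \emph{cap} at $\Gamma$.

The resulting manifold $(\hat M_L,\hat g)$ is smooth. It is diffeomorphic to $M$, since each wall cuts off a ball by Alexander's theorem. It is admissible by \eqref{eq_lateral}. Each end is increasing away from its tip by \eqref{eq_contr}, and $\hat g=g$ outside the sets $\{t<1/L\}$.

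\subsection{Flux estimate}

Assertion (1) of Theorem \ref{thm_cap} (capping) follows from the next proposition, because a solution in $\hat M_L$ that avoids the sets $\{t\leq1/L\}$ belongs to $\Sol(N)$.

\begin{proposition}[solutions avoid the necks]
Given $\Lambda$, for all sufficiently large $L$ no solution in $\hat M_L$ of area at most $\Lambda$ meets $\{t\leq1/L\}$.
\end{proposition}

\begin{proof}
Suppose that there are such solutions $S=S_L$ for a sequence $L\to\infty$. We may assume that they all meet $\{t\leq 1/L\}$ in the same end, and we work in this end. Constants are independent of $L$.

By the maximum principle $S$ is not contained in $\{t<\delta\}$. Being connected, it meets every leaf with $1/L\leq t\leq\delta$. On the other hand, $\{-L\leq t\leq-1\}$ has uniformly bounded geometry, so by monotonicity a minimal surface crossing it has area at least $cL$. Thus $S\subset\{t>-L\}$ within the end, for large $L$.

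The vector field $\partial_t=f_\sigma^2\nabla t$ is tangent to $\partial\hat M_L$. On $\{t\geq -L\}$ the tensor $T=\frac12\mathcal L_{\partial_t}\hat g$ has no mixed components, satisfies $|T|\leq C\sigma'$, and has trace $\sigma'\cdot(\partial_t\ell)(x,\sigma)\leq C\sigma$ along the leaves. Write the unit normal of $S$ as $\cos\vartheta\,e+\sin\vartheta\,e'$, with unit vectors $e$ normal and $e'$ tangent to the leaf. Then $\sin^2\vartheta=f_\sigma^2|\nabla^St|^2$, and
\begin{align*}
\operatorname{div}_S\partial_t&=\operatorname{tr}_{\mathrm{leaf}}T+\sin^2\vartheta\,\big(T(e,e)-T(e',e')\big)\\
&\leq C\sigma+C\sigma'f_\sigma^2|\nabla^St|^2.
\end{align*}
Consider the flux $Q(r)=\int_{S\cap\{t=r\}}f_\sigma^2|\nabla^St|$. The divergence theorem on $S\cap\{t<r\}$ and the co-area formula give, for almost every $r<\delta$,
\[
Q(r)\leq C\int_{S\cap\{t<r\}}\sigma+C\int_{-L}^r\sigma'(s)Q(s)\,ds.
\]
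Since $\int\sigma'\leq\delta$, Gr\"onwall's inequality yields
\begin{equation}\label{eq_flux}
Q(r)\leq C\int_{S\cap\{t<r\}}\sigma.
\end{equation}

Set $r_j=2^{-j}\delta$ and $A_j=\{r_{j+1}\leq t<r_j\}$. After passing to a subsequence, the limits $a_j=\lim_L|S_L\cap A_j|$ exist for all $j\geq0$. We have $\sum a_j\leq\Lambda$, so the tails $b_j=\sum_{i\geq j}a_i$ tend to zero. Since $S_L$ meets the middle leaf of $A_j$, monotonicity gives
\begin{equation}\label{eq_lower}
a_j\geq c\,4^{-j}.
\end{equation}
For any fixed $n$ and large $L$, the set $\{t<r_n\}$ contributes at most $r_n\Lambda$ to the integral in \eqref{eq_flux}. Letting $n\to\infty$, we see that
\[
\limsup_{L\to\infty}\int_{S_L\cap\{t<r_{j-1}\}}\sigma\leq r_{j-1}b_{j-1}.
\]
Hence, with $A_j^*=A_{j-1}\cup A_j\cup A_{j+1}$, the co-area formula and \eqref{eq_flux} imply
\begin{equation}\label{eq_energy}
\limsup_{L\to\infty}\int_{S_L\cap A_j^*}|\nabla^St|^2\leq Cr_j^2b_{j-1}.
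\end{equation}

For functions $\chi$ supported where $\hat g=g$ we have the Sobolev inequality
\[
\Big(\int_S\chi^2\Big)^{1/2}\leq C\int_S\big(|\nabla^S\chi|+|\chi|\big),\qquad C=C(M,g).
\]
This is the Michael-Simon inequality \cite{MS} for an isometric embedding of $M$ in Euclidean space. Its boundary term $\int_{\partial S}|\chi|$ is controlled by the divergence theorem, applied to $|\chi|$ times an extension of the normal of $\partial M$. Take $\chi=\chi(t)\in[0,1]$ supported in $A_j^*$, with $\chi=1$ on $A_j$ and $|\chi'|\leq C/r_j$. Using Cauchy-Schwarz and \eqref{eq_energy}, and letting $L\to\infty$, we obtain
\[
a_j\leq C(a_{j-1}+a_j+a_{j+1})\,b_{j-1}\qquad(j\geq1).
\]
Summing over all indices from $j$ on gives $b_j\leq Cb_{j-1}^2$. Since $b_j\to0$, it follows that $b_j$ decays doubly exponentially. This contradicts \eqref{eq_lower}.
\end{proof}

\subsection{Sweepouts of bounded area}

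To prove assertion (2), we stretch each slice only at places where we have first made it thin.

\begin{proposition}[uniform area bound]
The manifolds $\hat M_L$ have $p$-sweepouts whose areas are bounded independently of $L$.
\end{proposition}

\begin{proof}
Let $M_*$ be the manifold obtained from $N$ by attaching necks $\Gamma\times[-1,0]$ and caps, equipped with any fixed metric. Transport the standard sweepout to $M_*$ by a diffeomorphism, and call it $\Phi$. We will construct diffeomorphisms $\Psi_z:M_*\to\hat M_L$, continuous in $z\in X$, whose area Jacobian on $\Phi(z)$ is bounded independently of $L$ and $z$. Then $z\mapsto\Psi_z(\Phi(z))$ is a $p$-sweepout with the desired bound.

We let $\Psi_z$ be the identity on $N$ and a translation on the caps. It remains to treat one neck, on which $\hat g$ is uniformly equivalent to a product metric.

Each slice misses some point of $\Gamma\times(-1,0)$, and if $\Gamma$ is a disk we can choose this point in $\partial\Gamma\times(-1,0)$. By compactness there are a finite open cover $\{O_j\}$ of $X$, points $x_j\in\Gamma$ (on $\partial\Gamma$ in the disk case) with neighborhoods $U_j$, and open intervals $J_j\subset(-1,0)$, such that
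\[
\Phi(z)\cap(U_j\times J_j)=\emptyset\qquad\text{for }z\in O_j.
\]
Passing to subintervals, we may assume that the $J_j$ are disjoint.

Use stereographic coordinates to identify $\Gamma\setminus\{x_j\}$ with a plane or a closed half plane. For $0<\lambda\leq1$ let $\phi^j_\lambda$ be the diffeomorphism of $\Gamma$ given by multiplication by $\lambda$. Then
\begin{equation}\label{eq_dilation}
|d\phi^j_\lambda|\leq C\lambda,\qquad|\partial_\lambda\phi^j_\lambda|\leq C\qquad\text{on }\Gamma\setminus U_j.
\end{equation}

Let $\{\alpha_j\}$ be a partition of unity subordinate to $\{O_j\}$, and let $\beta_j:X\to[0,1]$ be continuous, supported in $O_j$, and equal to 1 on $\operatorname{supp}\alpha_j$. Let $\zeta_j(t)$ be a smooth nonincreasing function that drops from 1 to 0 within a compact subinterval of $J_j$. Let $\chi_j(t)\in[0,1]$ be smooth, supported in $J_j$, and equal to 1 on $\operatorname{supp}\zeta_j'$. Set $\lambda_j=1-(1-L^{-1})\beta_j(z)\chi_j(t)$, and define
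\[
\Psi_z(x,t)=\Big(x',\ t-(L-1)\sum_i\alpha_i(z)\zeta_i(t)\Big),
\]
where $x'=\phi^j_{\lambda_j}(x)$ if $t\in J_j$, and $x'=x$ if $t$ lies in none of the $J_j$. This is a diffeomorphism from $\Gamma\times[-1,0]$ to $\Gamma\times[-L,0]$ that matches the maps already defined.

Consider a point of $\Phi(z)$ in the neck. Unless $t\in J_j$ and $z\in O_j$ for some $j$, the map $\Psi_z$ is locally a translation. In the remaining case \eqref{eq_dilation} applies. So $d\Psi_z$ stretches vectors tangent to $\Gamma$ by at most $C\lambda_j$. It stretches $\partial_t$ by at most $C$ where $\alpha_j\zeta_j'=0$, and by at most $CL$ elsewhere. But $\lambda_j=1/L$ wherever $\alpha_j\zeta_j'\neq0$. Since every 2-plane contains a unit vector tangent to $\Gamma$, the area Jacobian is bounded.
\end{proof}

\subsection{Intersection property}\label{sec_frankel}

We use the following results of Meeks-Yau \cite{MY1,MY2} (see also \cite[Theorem 12]{Amb}). A solid torus with mean-convex boundary contains a disk of least area among disks whose boundary is an essential curve in the boundary torus, and this disk is an embedded free-boundary minimal disk. Similarly, any Riemannian $S^2\times S^1$ contains a homotopically nontrivial sphere of least area, which is embedded because $S^2\times S^1$ contains no projective plane.

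\begin{proof}[Proof of Theorem \ref{thm_cap} (capping)]
Assertions (1) and (2) have been proved above. Fix $(\hat M,\hat g)$ for $\Lambda=\Lambda_0$, and suppose that $S_1,S_2\in\Sol(N)$ are disjoint. Let $W\subset\hat M$ be the region between them. Attach a handle $S_1\times[-2,2]$ to $W$ along $S_1$ and $S_2$, so as to obtain a solid torus or $S^2\times S^1$. Extend the handle coordinate $s$ to $|s|\leq2+\delta$, with $\delta$ small, by letting $|s|-2$ be the coordinate in the collars of $S_1$ and $S_2$ in $W$. As these surfaces are expanding, the area element has negative derivative with respect to $|s|$ for $|s|>2$.

Extend the metric over the handle in the form $f_s^2ds^2+g_s$, independently of $s$ for $|s|\leq1$. Now apply the operations (a) and (b) of Section \ref{sec_necks} within $\{|s|<2+\delta/2\}$. We can arrange that the boundary is mean-convex, that the area element has negative derivative with respect to $|s|$ whenever $s\neq0$, and that on $\{|s|\leq\frac12\}$ the metric is $R^2$ times a fixed metric, with $R$ as large as we wish.

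Let $S$ be the least area disk or sphere. Comparison with a leaf in the collar of $S_1$ gives $|S|<|S_1|$. For large $R$, monotonicity shows that $S$ misses $\{s=0\}$. The maximum principle for $-|s|$ then shows that $S$ misses $\{|s|\leq2+\delta\}$. Thus $S\in\Sol(\hat g,\Lambda_0)=\Sol(N)$. But then $S$ is expanding, so nearby leaves have smaller area. This contradicts the choice of $S$.
\end{proof}

\section{A ball without minimal disks}

In this section we prove Theorem \ref{thm_none} (nonexistence), by removing a tiny ball from a 3-sphere away from its minimal spheres.

Let $g$ be a bumpy metric on $S^3$ that is smoothly close to the unit round metric $\bar g$ \cite{White91}. By the Choi-Schoen compactness theorem \cite{CS} it has only finitely many embedded minimal spheres. Fix a point $o$ that lies on none of them, and let $r$ be the $\bar g$-distance from $o$. After pulling back by a diffeomorphism that matches the normal coordinates of the two metrics at $o$, we may assume that
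\begin{equation}\label{eq_close}
|\bar\nabla^i(g-\bar g)|\leq\gamma\,r^{2-i}\qquad(i=0,1,2),
\end{equation}
where $\gamma>0$ is as small as we wish. For small $\eps>0$, the ball $M_\eps=\{r\geq\eps\}$ has positive sectional curvature and concave boundary.

\subsection{Area bound}

We adapt the eigenvalue estimate of Choi-Wang \cite{CW}, whose free-boundary and weighted versions are in \cite{FL,BW}. Those versions require a convex boundary, which we obtain by a conformal change.

\begin{lemma}[area bound]\label{lem_area}
If $\gamma$ is small, then for all small $\eps$ every embedded free-boundary minimal disk $S\subset(M_\eps,g)$ has $|S|\leq80\pi$.
\end{lemma}

\begin{proof}
Set $w=-\log\sin(r/2)\geq0$ and $\tilde g=e^{2w}g$. By the conformal change formulas,
\begin{align*}
P&:=\widetilde{\mathrm{Ric}}+2\tilde\nabla^2w+\tfrac43\,dw\otimes dw\\
&\phantom{:}=\mathrm{Ric}+\nabla^2w-\tfrac53\,dw\otimes dw+(|\nabla w|^2-\Delta w)\,g.
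\end{align*}
Write $c=\cot(r/2)$, so that $e^{2w}=1+c^2$ and $w'=-c/2$. For $g=\bar g$, the eigenvalues of $P$ with respect to $g$ are $\frac32+\frac13c^2$ in the radial direction and $\frac32+\frac14c^2$ in the tangential directions. The principal curvatures of $\partial M_\eps$ with respect to $\tilde g$ are $e^{-w}$ times
\begin{equation}\label{eq_convex}
-\cot\eps+\tfrac12\cot(\eps/2)=\tfrac12\tan(\eps/2).
\end{equation}
By \eqref{eq_close}, passing from $\bar g$ to $g$ changes $P$ by $O(\gamma)$ and \eqref{eq_convex} by $O(\gamma\eps)$. So for small $\gamma$, independent of $\eps$, we have $P\geq\frac15\tilde g$ and $\partial M_\eps$ is $\tilde g$-convex.

Until the last paragraph of the proof, all quantities refer to $\tilde g$ and all integrals carry the weight $e^{-2w}$. The weighted area is the $g$-area, so $S$ has mean curvature $2\partial_\nu w$ and meets $\partial M_\eps$ orthogonally. Let $\Delta_w=\Delta-2\langle\nabla w,\nabla\cdot\rangle$, and let $\Delta_w^S$ be the analogous operator on $S$. Let $\phi$ be a Neumann eigenfunction of $-\Delta_w^S$ for the first nonzero eigenvalue $\lambda$.

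Choose the side $\Omega$ of $S$ for which $\int_SA(\nabla\phi,\nabla\phi)\geq0$, where $A=\nabla\nu$ and $\nu$ is the outward normal. Solve $\Delta_wu=0$ in $\Omega$, with $u=\phi$ on $S$ and Neumann conditions on $\partial M_\eps$. The two faces meet at a right angle, so even reflection across $\partial M_\eps$ shows that $u\in W^{2,s}$ for all $s<\infty$. As in \cite{FL}, this justifies the integrations by parts below.

Since $|\nabla^2u|^2\geq\frac13(\Delta u)^2=\frac43\langle\nabla w,\nabla u\rangle^2$, Bochner's formula gives $\frac12\Delta_w|\nabla u|^2\geq P(\nabla u,\nabla u)$. Hence
\[
\frac15\int_\Omega|\nabla u|^2\leq\int_{\partial\Omega}\nabla^2u(\nabla u,\nu).
\]
On $\partial M_\eps$ the integrand is nonpositive, by convexity and the Neumann condition. On $S$ we have $\nabla^2u(\nu,\nu)=-\Delta^S_w\phi=\lambda\phi$, so the integrand equals
\[
\langle\nabla\phi,\nabla^S\partial_\nu u\rangle-A(\nabla\phi,\nabla\phi)+\lambda\phi\,\partial_\nu u.
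\]
Its integral is at most $2\lambda\int_S\phi\,\partial_\nu u=2\lambda\int_\Omega|\nabla u|^2$. Thus $\lambda\geq\frac1{10}$.

In terms of $g$, this says that every function $v$ on $S$ with mean zero satisfies
\[
\int_Sv^2\leq10\int_Se^{-2w}|\nabla v|^2\leq10\int_S|\nabla v|^2.
\]
Following Hersch \cite{Hersch}, embed $S$ conformally in the unit 2-sphere so that the three coordinate functions have mean zero. Their total energy is at most $8\pi$, and so $|S|\leq80\pi$.
\end{proof}

\subsection{Proof of the nonexistence theorem}

\begin{proof}[Proof of Theorem \ref{thm_none} (nonexistence)]
We show that $M_\eps$ has the required property for small $\eps$. Otherwise there are embedded free-boundary minimal disks $S_i\subset M_{\eps_i}$ with $\eps_i\to0$. Their areas are bounded by Lemma \ref{lem_area} (area bound). Since $\partial M_{\eps_i}$ is concave, $\partial S_i$ has negative geodesic curvature in $S_i$, and Gauss-Bonnet bounds $\int_{S_i}|A|^2$.

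By the curvature estimate and the removable singularity theorem of \cite{CS,White87}, a subsequence converges to a closed embedded minimal surface $S_\infty\subset(S^3,g)$, smoothly and with finite multiplicity away from a finite set containing $o$. The lifting argument after Theorem \ref{thm_cpt} (compactness) shows that the components of $S_\infty$ are spheres.

Fix $r_0>0$ such that the level sets of $r$ in $\{0<r\leq r_0\}$ are strictly convex spheres. By the maximum principle, $S_i$ is not contained in $\{r\leq r_0\}$. Being connected, it meets every level set with $\eps_i\leq r\leq r_0$. Hence $o\in S_\infty$, contrary to the choice of $o$.
\end{proof}

\end{document}
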